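\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{clly}[theorem]{Corollary}
\newtheorem*{intro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{introdef}{Definition}
\newtheorem*{cnv}{Conventions}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Nov}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HR}{\mathbb{H}^2\times\R}
\newcommand{\rk}{\operatorname{rk}}
\title{Absolute profinite rigidity for Seifert fibre spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine all finitely generated residually finite groups with the same finite quotients as the fundamental group of a compact orientable Seifert fibre space. For closed manifolds the only coincidences come from Hempel's rescaling of Seifert invariants. For manifolds with boundary there are none. The main step is to prove that free groups and closed orientable surface groups are determined by their finite quotients among all finitely generated residually finite groups. For free groups this answers a question of Remeslennikov.
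\end{abstract}

\section{Introduction}

Suppose that a finitely generated residually finite group $G$ has the same finite quotients as the fundamental group of a closed Seifert fibre space $M$. What can $G$ be? If we are promised that $G$ is the fundamental group of a closed orientable 3-manifold, the answer is due to Wilkes \cite{Wil17}, building on Wilton and Zalesskii \cite{WZ17}: either $G\cong\pi_1M$, or the two groups are related by a construction of Hempel \cite{Hem14}. Without the promise, one must first recover a manifold from the finite quotients. The relevant notion is the following.

\begin{introdef}
A finitely generated residually finite group $G$ is \emph{absolutely profinitely rigid} if every finitely generated residually finite group with profinite completion isomorphic to $\hat G$ is isomorphic to $G$.
\end{introdef}

Much is known about rigidity within a prescribed class. Bridson, Conder and Reid \cite{BCR16} treated Fuchsian groups among lattices in connected Lie groups, and Wilton \cite{Wt18,Wt21} treated free and surface groups among limit groups. Piwek \cite{Piw23} extended the work of Wilkes to central extensions with centre of higher rank. Xu treated bounded Seifert fibre spaces among 3-manifolds \cite{Xu24}, and lattices in $\mathrm{PSL}_2(\mathbb C)$ among themselves \cite{Xu26}.

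Absolute results are much scarcer. Bridson, McReynolds, Reid and Spitler \cite{BMRS20,BMRS21} proved absolute rigidity for certain arithmetic Kleinian groups and finitely many triangle groups. Bridson, Reid and Spitler \cite{BRS23} proved it for the Seifert fibre spaces over ten triangle orbifolds. The case of $\Sigma\times\mathbb S^1$, for $\Sigma$ a compact hyperbolic surface, contains the rigidity problem for surface groups and Remeslennikov's question for free groups \cite[Question 15]{NRR82}. Jaikin-Zapirain \cite{JZ23} showed that a group with the finite quotients of a free or surface group is RFRS. Jaikin-Zapirain and Morales \cite{JM23} recognised closed surface groups under the additional hypotheses that the cohomological dimension is two and the second $L^2$-Betti number vanishes.

We solve the absolute problem for all compact orientable Seifert fibre spaces. Let $M$ be closed with geometry $\HR$, and write its Seifert invariants in unnormalised form as $(p_i,q_i)$ with $\sum q_i/p_i=0$. For $\kappa$ coprime to every $p_i$, let $M_\kappa$ be the manifold with the same base orbifold and invariants $(p_i,\kappa q_i)$. It depends only on $\kappa$ modulo $\prod p_i$.

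\begin{intro}
Let $M$ be a compact orientable Seifert fibre space. Then either:
\begin{itemize}
\item $\pi_1M$ is absolutely profinitely rigid; or
\item $M$ is closed with geometry $\HR$, and the finitely generated residually finite groups with the same finite quotients as $\pi_1M$ are exactly the groups $\pi_1M_\kappa$.
\end{itemize}
\end{intro}

No hypothesis on peripheral subgroups is made when $M$ has boundary. In particular, all torus knot groups are absolutely profinitely rigid, as are the groups of all Seifert fibred integral homology spheres. The heart of the matter is the corresponding statement for the base.

\begin{intro}
Finitely generated free groups, closed orientable surface groups and finitely generated Fuchsian groups are absolutely profinitely rigid.
\end{intro}

The proof has two independent halves. In Section \ref{sec:pro2} we show that a finitely generated residually-2 group with the pro-2 completion of a surface is virtually a free factor of an HNN extension of a free group. The main input is Kielak's theorem on Novikov rings \cite{Kie20}. It has been used before to produce free kernels under hypotheses on cohomological dimension \cite{KL24,FLS26}; we instead restrict cocycles to the kernel and apply Stallings' theorem on ends. Baumslag's parafree conjecture for finitely generated groups follows along the way (Corollary \ref{parafree}). In Section \ref{sec:graphs} we show that one-ended groups with such a splitting have non-zero second homology in a finite cover, by constructing finite quotients of the module $H^2(L;\mathbb F_2L)$. Finite quotients of this module also play a central part in \cite{JM23}. Sections \ref{sec:orbs} and \ref{sec:thms} put the two halves together.

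\begin{cnv}
The following conventions apply throughout:
\begin{itemize}
\item manifolds are compact and connected, and 3-manifolds are orientable;
\item abstract groups are \emph{not} assumed to be finitely presented;
\item Fuchsian groups are finitely generated, non-elementary, discrete subgroups of $\mathrm{PSL}_2(\R)$;
\item $k$ is the field with two elements, $b_i(G)$ is a rational Betti number and $b_i(G;k)$ is a mod 2 Betti number;
\item modules are left modules, $I_G$ is the augmentation ideal of $\Q G$, and $T_G$ denotes the coinvariants of a $G$-module $T$.
\end{itemize}
\end{cnv}

\section{Preliminaries}

\subsection{Profinite completions}
We use the following standard facts; see \cite{RZ10,Ser97,GJZ08,Wil17}. Finitely generated groups have the same finite quotients if and only if their profinite completions are isomorphic. Finitely generated profinite groups are Hopfian. If $R$ is normal in $G$, then $\widehat{G/R}=\hat G/\bar R$. If moreover $R$ is finitely generated and $G/R$ is a 2-orbifold group, then $\bar R\cong\hat R$. The groups of 2-orbifolds and of Seifert fibre spaces are good in the sense of Serre. A good residually finite group of finite cohomological dimension has torsion-free completion.

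\subsection{RFRS groups and Novikov rings}
A group $G$ is \emph{RFRS} if it has a chain $G=G_0\geq G_1\geq\cdots$ of finite index normal subgroups with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$. Such groups are torsion-free, and their subgroups are RFRS. The ring $\Q G$ embeds in the Linnell division ring $\D(G)$. For a $\Q G$-module $T$ we put
\[\dim_GT=\dim_{\D(G)}\D(G)\otimes_{\Q G}T.\]
If $G$ is non-trivial and finitely generated, then $\dim_GI_G=1+b_1^{(2)}(G)$.

Let $\phi\colon G\to\Z$ be an epimorphism from any group. The \emph{Novikov ring} $\Nov^+(G)$ consists of the series $\sum_{n\geq n_0}x_n$, where $x_n\in\Q G$ is supported on $\phi^{-1}(n)$. The ring $\Nov^-(G)$ is defined in the same way using $-\phi$.

\begin{prop}\label{linnell}
Let $G$ be a finitely generated RFRS group and $T$ a finitely generated $\Q G$-module.
\begin{enumerate}
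\item If $W\leq G$ then $\D(W)\subseteq\D(G)$. If $W$ has finite index, then $\D(G)=\D(W)\otimes_{\Q W}\Q G$.
\item Given $\phi$ and a sign, there is a division ring $\mathcal E^\pm\supseteq\Q G$ containing both $\D(G)$ and $\Nov^\pm(G)$.
\item $\dim_GT\leq\dim_\Q T_G$.
\item $\dim_GT\geq\limsup_i\dim_\Q T_{G_i}/[G:G_i]$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1) and (2) see \cite[Section 3]{OS24}; the ring $\mathcal E^\pm$ is a skew Laurent series ring over $\D(\ker\phi)$. Part (3) holds because $\D(G)$ is the universal division ring of fractions of $\Q G$ \cite[Corollary 1.3]{JZ21}. For finitely presented $T$, part (4) holds with equality by L\"uck approximation \cite{Luc94a}. In general $T$ is a quotient of a finitely presented module of the same dimension.
\end{proof}

\begin{theorem}[Kielak]\label{kielak}
Let $G$ be a non-trivial finitely generated RFRS group and $T$ a finitely generated $\Q G$-module with $\dim_GT=0$. Then there are a finite index subgroup $H$ and an epimorphism $\phi\colon H\to\Z$ such that $\Nov^\pm(H)\otimes_{\Q H}T=0$ for both signs.
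\end{theorem}
Indeed, $T$ is a quotient of the cokernel of a square matrix which is invertible over $\D(G)$. Theorem 5.2 of \cite{Kie20}, applied to the resulting two-term complex, gives a finite index subgroup and a non-empty, open, antipodally symmetric set of characters for which the Novikov homology vanishes. We take $\phi$ to be a rational point of this set, suitably scaled.

\subsection{Finite modules}
The first lemma is known; compare \cite{RR94}.

\begin{lem}\label{rfmod}
Let $F$ be a finitely generated free group and $Q$ a finitely presented $kF$-module. Every finite-dimensional subspace of $Q$ injects into some finite quotient module.
\end{lem}
\begin{proof}
Fix a basis of $F$ and a finite presentation of $Q$ with generators $q_j$. Let $Q_0$ be the span of the $gq_j$ with $|g|\leq n$. Take $n$ so large that $Q_0$ contains the given subspace and all group elements in the relations have length at most $n$. Each basis element $x$ gives a linear isomorphism $Q_0\cap x^{-1}Q_0\to xQ_0\cap Q_0$, which we extend to an automorphism of $Q_0$. This defines a new action of $F$ on $Q_0$, under which $g$ still sends $q_j$ to $gq_j$ when $|g|\leq n$. So the relations hold, and there is a module map $Q\to Q_0$ which is the identity on $Q_0$.
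\end{proof}

\begin{lem}\label{twist}
Let $O$ be a finite group and $M$ a finitely generated free $kO$-module. Any two embeddings of a $kO$-module in $M$ differ by an automorphism of $M$.
\end{lem}
\begin{proof}
The module $M$ is injective. The isomorphism between the two images extends to their injective hulls in $M$. These are direct summands, and their complements are isomorphic by the Krull--Schmidt theorem.
\end{proof}

\section{Groups with the pro-2 completion of a surface}\label{sec:pro2}

Fix a compact orientable surface $\Sigma$ with $\chi(\Sigma)=-r<0$. Put $b=1$ if $\Sigma$ is closed and $b=0$ otherwise. Let $\Delta$ be the pro-2 completion of $\pi_1\Sigma$, let $\Delta=\Delta_0\geq\Delta_1\geq\cdots$ be its Frattini series, and put $d_i=[\Delta:\Delta_i]$. Each $\Delta_i$ is the pro-2 completion of the group of a $d_i$-sheeted cover of $\Sigma$, so $\Delta_i^{\rm ab}$ is a free module of rank $rd_i+1+b$ over the 2-adic integers $\Z_2$. For $G\leq\Delta$ put $G_i=G\cap\Delta_i$.

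\begin{lem}\label{lower}
Let $G$ be a finitely generated dense subgroup of $\Delta$. Then $G$ is RFRS, and every finite index subgroup $N$ satisfies
\[b_1(N)\geq\dim_NI_N\geq r[G:N]+1.\]
\end{lem}
\begin{proof}
Since $\Delta_i^{\rm ab}$ is torsion-free, the chain $(G_i)$ shows that $G$ is RFRS. If $N$ has index $d$, then $I_G\cong I_N\oplus(\Q N)^{d-1}$ as $\Q N$-modules. By Proposition \ref{linnell}(1),
\begin{equation}\label{index}
\dim_NI_N=d(\dim_GI_G-1)+1.
\end{equation}
By density $b_1(G_i)\geq rd_i+1$, so $(I_G)_{G_i}$ has dimension at least $(r+1)d_i$. Proposition \ref{linnell}(4) gives $\dim_GI_G\geq r+1$. Now apply \eqref{index} and Proposition \ref{linnell}(3).
\end{proof}

The aim of this section is the following theorem.

\begin{theorem}\label{structure}
Let $G$ be a finitely generated residually-2 group with pro-2 completion $\Delta$. Then $b_1^{(2)}(G)=r$, and $G$ has a finite index subgroup $H$ such that:
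\begin{enumerate}
\item $H$ is free-by-cyclic, finitely presented and of type FP, with $\operatorname{cd}H\leq2$ and $\chi(H)=-r[G:H]$;
\item for some finitely generated free group $F$, the group $H*F$ is an HNN extension of a finitely generated free group $V$ along an isomorphism between free factors $A,A'$ of $V$, where $A\cap vA'v^{-1}=1$ for all $v\in V$.
\end{enumerate}
\end{theorem}

Let $G$ be as in the theorem. Then $H_1(G_i;\Z)\otimes\Z_2=\Delta_i^{\rm ab}$, so $b_1(G_i)=rd_i+1+b$. Lemma \ref{lower} and \eqref{index}, applied to $N=G_i$ with $i$ large, give $\dim_GI_G=r+1$. This is the first assertion.

\subsection{Thin subgroups}
For $g\in G$ write $[g]=1\otimes(g-1)\in\D(G)\otimes_{\Q G}I_G$. Call a subgroup $W\leq G$ \emph{thin} if the elements $[w]$, $w\in W$, span a subspace of dimension at most one.

\begin{lem}\label{thin}
Thin subgroups of $G$ are cyclic.
\end{lem}
\begin{proof}
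Let $W\neq1$ be thin. The natural map $\D(G)\otimes I_G\to\D(G)$ sends $[w]$ to $w-1$, so there is a single vector $y$ with $[w]=(w-1)y$ for all $w\in W$. Put $W_i=W\cap G_i$. The elements $[w]$, $w\in W_i$, lie in $\D(G_i)y$. Since $\D(G_i)\otimes I_{G_i}$ is a direct summand of $\D(G_i)\otimes_{\Q G_i}I_G=\D(G)\otimes I_G$, the subgroup $W_i$ is thin in $G_i$.

Let $\rho_i$ be the rank of the image of $W_i$ in $H_1(G_i;\Q)$. We claim that $\rho_i\leq2$. Otherwise choose $b_1(G_i)$ elements of $G_i$ which give a basis of $H_1(G_i;\Q)$, three of them in $W_i$. By Proposition \ref{linnell}(3), applied to the quotient of $I_{G_i}$ by the submodule they define, these elements span $\D(G_i)\otimes I_{G_i}$. By thinness their span has dimension at most $b_1(G_i)-2\leq rd_i$. This contradicts Lemma \ref{lower}.

The sequence $\rho_i$ is non-decreasing, so it is eventually constant. Let $R_i$ be the kernel of $W_i\to H_1(G_i;\Q)$. Then $R_{i+1}\leq R_i\leq W_{i+1}$. For large $i$, the map $W_{i+1}/R_{i+1}\to W_i/R_i$ is a map of free abelian groups of equal rank with finite cokernel, so $R_{i+1}=R_i$. Hence $R_i\leq\bigcap_jG_j=1$, and $W_i$ is free abelian of rank $\rho_i$.

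If $\rho_i=2$, then $\Delta_i$ contains commuting elements $u,u'$ which are independent in $\Delta_i^{\rm ab}$. The second lower central factor of $\Delta_i$ is $\bigwedge^2\Delta_i^{\rm ab}$, modulo the symplectic class when $\Sigma$ is closed. That class has rank at least four, so $u\wedge u'$ survives, a contradiction. Thus $W$ is torsion-free and virtually cyclic, hence cyclic.
\end{proof}

\subsection{A locally free kernel}
Choose $x_0,\dots,x_r\in G$ such that the $[x_i]$ form a basis of $\D(G)\otimes I_G$. Apply Theorem \ref{kielak} to $I_G/\sum_i\Q G(x_i-1)$, obtaining a subgroup $H_0$ of finite index $d$ and an epimorphism $\phi\colon H_0\to\Z$. Let $1=g_1,\dots,g_d$ represent the cosets $H_0g$, and put $s=d(r+1)$.

The $s$ elements $g_j(x_i-1)$ generate $\Nov^\pm(H_0)\otimes_{\Q H_0}I_G$. They become a basis over $\D(H_0)$, hence over the division ring $\mathcal E^\pm\supseteq\Nov^\pm(H_0)$. Therefore
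\begin{equation}\label{free}
\Nov^\pm(H_0)\otimes_{\Q H_0}I_G\ \text{ is free on the elements }\ g_j(x_i-1).
\end{equation}

\begin{lem}\label{noend}
The kernel of $\phi\colon H_0\to\Z$ has no finitely generated one-ended subgroup.
\end{lem}
\begin{proof}
Let $W$ be such a subgroup. By \eqref{free}, the map $c(w)=1\otimes(w-1)$ is a 1-cocycle on $W$ with values in $\Nov^+(H_0)^s$. Since $W\leq\ker\phi$, its component $c_n$ of degree $n$ is a cocycle with values in a free $\Q W$-module. As $W$ is finitely generated and one-ended, it has no first cohomology with free coefficients. So $c_n(w)=(w-1)y_n$ for some $y_n$ of degree $n$. For $n\ll0$ the cocycle $c_n$ vanishes on a finite generating set, and we take $y_n=0$. Then $y=\sum y_n$ lies in $\Nov^+(H_0)^s$ and $c(w)=(w-1)y$.

Thus the $c(w)$ span at most a line in
\[\mathcal E^+\otimes_{\Q H_0}I_G=\mathcal E^+\otimes_{\D(H_0)}\big(\D(G)\otimes_{\Q G}I_G\big).\]
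Hence the $[w]$ span at most a line over $\D(H_0)$, and so also over $\D(G)$. This contradicts Lemma \ref{thin}.
\end{proof}

It is convenient to have a basis of the form $\{g-1\}$ in \eqref{free}, and for this we add a free factor. Let $J$ be the free product of $H_0$ with the free group on $t,f_2,\dots,f_d$, and put $f_1=1$. Extend $\phi$ to $J$ by $\phi(t)=1$ and $\phi(f_j)=0$. Let $K$ be the kernel of $\phi\colon J\to\Z$.

\begin{lem}\label{J}
The following hold.
\begin{enumerate}
\item $K$ is locally free.
\item No non-trivial finitely generated subgroup of $K$ is normalised by an element of $J\smallsetminus K$.
\item There are $a_1,\dots,a_s\in K$ such that $t-1,a_1-1,\dots,a_s-1$ is a basis of $\Nov^\pm(J)\otimes_{\Q J}I_J$ for both signs.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A finitely generated one-ended subgroup of $K$ is conjugate into $H_0$ by the Kurosh theorem, so there is none. As $K$ is torsion-free, the theorems of Stallings and Grushko show that it is locally free.

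(2) Otherwise $J$ contains $W'=W\rtimes\Z$ with $W$ non-trivial, finitely generated and free. This group is freely indecomposable and not cyclic, so after conjugation it lies in $H_0$. It has $b_1^{(2)}(W')=0$ by \cite{Luc94b}, so $\dim_{W'}I_{W'}=1$ and $W'$ is thin. This contradicts Lemma \ref{thin}.

(3) Define $\sigma\colon G\to J$ by $\sigma(hg_j)=hf_j$ for $h\in H_0$. We have
\begin{align*}
I_G&=I_{H_0}\oplus\textstyle\bigoplus_{j\geq2}\Q H_0(g_j-1),\\
I_J&=(\Q J\otimes_{\Q H_0}I_{H_0})\oplus\textstyle\bigoplus_{j\geq2}\Q J(f_j-1)\oplus\Q J(t-1).
\end{align*}
So $\sigma$ induces an isomorphism $(\Q J\otimes_{\Q H_0}I_G)\oplus\Q J(t-1)\cong I_J$. It sends $g_j(x_i-1)$ to $f_j(y_{ij}-1)$, where $y_{ij}=f_j^{-1}\sigma(g_jx_i)$. By \eqref{free}, the elements $t-1$ and $y_{ij}-1$ form a basis over $\Nov^\pm(J)$. Replacing $y_{ij}$ by $y_{ij}t^{-\phi(y_{ij})}$ is an elementary change of basis.
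\end{proof}

\subsection{The splitting}
Put $a_{i,n}=t^na_it^{-n}$ for $1\leq i\leq s$ and $n\in\Z$.

\begin{lem}\label{relfg}
The $a_{i,n}$ are linearly independent in $H_1(K;\Q)$. The group $K$ is generated by the $a_{i,n}$ together with a finite set $Y$.
\end{lem}
\begin{proof}
The Laurent series field $\Q((t))$ is a quotient of $\Nov^+(J)$. The homomorphism $K\to\Q((t))\otimes_{\Q J}I_J$ given by $g\mapsto1\otimes(g-1)$ sends $a_{i,n}$ to $t^n\otimes(a_i-1)$. These are independent over $\Q$ by Lemma \ref{J}(3).

Let $J'=\langle t,a_1,\dots,a_s\rangle$ and let $T$ be the kernel of the augmentation $\Q[J/J']\to\Q$. Then $T$ is the quotient of $I_J$ by the submodule generated by $t-1$ and the $a_i-1$, so $\Nov^\pm(J)\otimes T=0$. Take a presentation of $T$ with finitely many generators $e_j$. Each $e_j$ is a finite $\Nov^+(J)$-linear combination of relations. Truncating the coefficients in high degree shows that, in $T$, each $e_j$ is a $\Q K$-linear combination of elements $t^ne_{j'}$ with $1\leq n\leq n_0$, for some $n_0$. Using $\Nov^-(J)$, the same holds with $-n_0\leq n\leq-1$. By induction, the $t^ne_j$ with $|n|\leq n_0$ generate $T$ over $\Q K$.

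Now $K$ is transitive on $J/J'$, and the stabiliser $K\cap J'$ is generated by the $a_{i,n}$. Choose a finite set $Y\subseteq K$ such that the elements $(y-1)J'$, $y\in Y$, generate $T$ over $\Q K$. Put $K'=\langle K\cap J',Y\rangle$. The surjection from $T$ to the augmentation kernel of $\Q[K/K']$ kills these generators, so $K'=K$.
\end{proof}

The next argument is a version of the rank minimisation of Feighn and Handel \cite{FH99}. For the splittings of free-by-cyclic groups to which it leads, compare \cite{Mut21,Lin26}.

\begin{proof}[Proof of Theorem \ref{structure}]
\emph{Step 1: $K$ is free.} For a finite set $P$ of pairs $(i,n)$, let $K_P$ be generated by $Y$ and the corresponding $a_{i,n}$. It is free by Lemma \ref{J}(1). The integer $\rk K_P-|P|$ does not increase when $P$ is enlarged, and it is non-negative by Lemma \ref{relfg}. Let $P_0$ minimise it. A surjection between free groups of the same finite rank is an isomorphism. So whenever $P_0\subseteq P\subseteq P'$, the group $K_{P'}$ is the free product of $K_P$ and the free group on the $a_{i,n}$ indexed by $P'\smallsetminus P$. Taking the union over $P'$, we see that $K$ is the free product of $K_P$ and the free group on all the remaining $a_{i,n}$.

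\emph{Step 2: $J$ is an HNN extension.} Write $X_n=\langle a_{1,n},\dots,a_{s,n}\rangle$, and let $K[n,n']$ be generated by $Y$ and $X_n,\dots,X_{n'}$. Choose $\ell$ so large that $K[1-\ell,\ell]$ contains $tYt^{-1}$ and $t^{-1}Yt$, and that $|n|<\ell$ for all $(i,n)\in P_0$. Put $A_0=K[-\ell,\ell]$ and $A_j=t^jA_0t^{-j}$. Checking generators gives $A_1=K[1-\ell,\ell+1]$. Thus $V_1=K[-\ell,\ell+1]$ satisfies
\[V_1=A_0*X_{\ell+1}=X_{-\ell}*A_1.\]
Form the HNN extension of $V_1$ whose stable letter conjugates $A_0$ to $A_1$ as $t$ does. The kernel of its map to $\Z$ is the amalgam of the groups $t^jV_1t^{-j}$ along the $A_j$. By the displayed equation this is the free product of $A_0$ and the $X_n$ with $|n|>\ell$, which is $K$. So the HNN extension is $J$.

In particular $J$ has a finite aspherical 2-complex, and $\chi(J)=-s$. Its free factor $H_0$ is therefore finitely presented, of type FP and of cohomological dimension at most two, with $\chi(H_0)=-s+d=-rd$. It is free-by-cyclic by Step 1. So (1) holds for every finite index subgroup of $H_0$.

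\emph{Step 3: distant edge groups are disjoint.} We use free factor systems of $K$ with finitely generated factors; see \cite[Section 2.6]{BFH00}. For such a system $\FF$, let $c(\FF)$ be the sum of $2\rk C-1$ over its conjugacy classes $[C]$ of non-trivial factors. The meet $\FF\wedge\FF'$ consists of the classes of the non-trivial groups $C\cap gC'g^{-1}$, where $[C]\in\FF$, $[C']\in\FF'$ and $g\in K$. By the Kurosh theorem it is a free factor system, and $c(\FF\wedge\FF')\leq c(\FF)$ with equality only if $\FF\wedge\FF'=\FF$.

Let $\FF_0=\{[A_0]\}$ and $\FF_{j+1}=\FF_j\wedge t\FF_jt^{-1}$. A non-trivial element is conjugate into a factor of $\FF_j$ exactly when it is conjugate in $K$ into each of $A_0,\dots,A_j$. For some $j$ we have $c(\FF_{j+1})=c(\FF_j)$, and then $\FF_j=\FF_{j+1}=t\FF_jt^{-1}$. If $\FF_j$ were non-empty, a positive power of $t$ would fix the class of a factor, contrary to Lemma \ref{J}(2). So $\FF_j$ is empty. Put $m=j+1$. An element conjugate in $K$ into both $A_0$ and $A_m$ fixes edges at heights $0$ and $m$ in the Bass--Serre tree of $J$, hence edges at all intermediate heights. It is therefore trivial.

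Finally, $\phi^{-1}(m\Z)\leq J$ is the HNN extension of $V=\langle A_0,\dots,A_m\rangle$ with stable letter $t^m$ and associated subgroups $A_0$ and $A_m$. These are free factors of $K$, hence of $V$. Since $\phi(H_0)=\Z$, the Kurosh theorem gives $\phi^{-1}(m\Z)=H*F$, where $H=H_0\cap\phi^{-1}(m\Z)$ and $F$ is finitely generated and free.
\end{proof}

Recall that a group is \emph{parafree} if it is residually nilpotent and has the same lower central quotients as a free group.

\begin{clly}\label{parafree}
A non-trivial finitely generated parafree group $G$ is virtually free-by-cyclic, $\operatorname{cd}G\leq2$, and $H_2(G;\Z)=0$.
\end{clly}
\begin{proof}
We may assume $b_1(G)=r+1\geq2$. The group is residually torsion-free nilpotent, hence residually-2, and its pro-2 completion is free. So Theorem \ref{structure} applies. By Serre's theorem on finite extensions, $G$ is of type FP with $\operatorname{cd}G\leq2$, and $\chi(G)=-r$. Hence $H_2(G;\Z)$ is free abelian of rank $\chi(G)-1+b_1(G)=0$.
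\end{proof}

\section{Cohomology of graphs of free groups}\label{sec:graphs}

\begin{defn}
An action of a group $L$ on a tree $T$, without inversions, is \emph{admissible} if:
\begin{itemize}
\item the vertex and edge stabilisers are finitely generated free groups;
\item the stabilisers of distinct edges intersect trivially;
\item $L$ induces the full profinite topology on each vertex stabiliser.
\end{itemize}
\end{defn}

\begin{theorem}\label{virtualH2}
Let $L$ be a finitely generated one-ended group with an admissible action on a tree. Then $b_2(N;k)\geq1$ for some finite index normal subgroup $N$. If $b_2(N;k)\leq1$ for all such $N$, then $L$ is virtually a closed surface group.
\end{theorem}

The group $L$ is torsion-free and not free, so it fixes no vertex. We always pass to the minimal subtree. Then $T/L$ is finite, and the edge stabilisers are non-trivial because $L$ is one-ended. Every vertex has valence at least two, so the vertex stabilisers are not cyclic.

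Fix a vertex $v$ and write $V=L_v$. Let $X$ be a Cayley tree of $V$, with space of ends $\partial V$; we choose these trees equivariantly in $v$. For an edge $e$ at $v$, let $X_e\subseteq X$ be the minimal $L_e$-invariant subtree, with space of ends $\partial L_e\subseteq\partial V$.

There are finitely many $V$-orbits of pairs $(e,x)$ with $x$ a vertex of $X_e$, say $n$, and $V$ acts freely on $X$. So each vertex of $X$ lies in finitely many $X_e$. Moreover, if $X_e\cap X_{e'}$ has more than $\delta=n^2$ vertices, then one of them is moved to another by an element of $L_e\cap L_{e'}$. Hence
\begin{equation}\label{overlap}
X_e\cap X_{e'}\ \text{ has at most $\delta$ vertices when }e\neq e'.
\end{equation}

\subsection{Cleaving}
A \emph{cut} is a non-empty proper clopen subset $U$ of $\partial V$. It \emph{separates} a subset of $\partial V$ if that subset meets both $U$ and its complement $U^c$, and it separates an edge $e$ at $v$ if it separates $\partial L_e$. Two cuts are \emph{nested} if one of them or its complement is disjoint from the other or its complement.

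We first simplify $T$. Moves of this kind go back to Diao and Feighn \cite{DF05} and Touikan \cite{Tou15}, and the outcome is close to the one-ended halfspaces of Mihalik and Shepherd \cite{MS}.

\begin{prop}\label{cleave}
The admissible action can be chosen so that, at every vertex, every cut separates at least two edges.
\end{prop}

We need two lemmas.

\begin{lem}\label{nest}
If some cut separates no edge, then some such cut is nested with all its $V$-translates. If some cut separates no edge other than $e$, then some such cut is nested with all its $L_e$-translates.
\end{lem}
\begin{proof}
Form a connected graph $X^*$ from $X$ by coning off the vertex set of $X_{e'}$ for every edge $e'$ at $v$, omitting $e$ in the second case. The group $V$, respectively $L_e$, acts on $X^*$.

A cut as in the hypothesis is the set of ends of a set of vertices of $X$ with finite coboundary. Each coned subtree has all but finitely many of its vertices on one side, and all but finitely many of these subtrees lie entirely on one side. Assigning each cone point to that side gives a set of vertices of $X^*$ with finite coboundary, such that both it and its complement contain rays.

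By Dunwoody's theorem \cite{Dun82}, there is an infinite set of vertices of $X^*$, with infinite complement and finite coboundary, which is nested with all its images under automorphisms of $X^*$. All but finitely many neighbours of a cone point lie on the same side as that point. So this set and its complement both meet $X$ in infinite sets, and they determine a cut which separates none of the coned edges.
\end{proof}

\begin{lem}\label{dual}
Let $U$ be a cut nested with all its $V$-translates. Then $V$ acts on a tree $S$, without inversions, with one orbit of edges and with trivial edge stabilisers, whose half-trees correspond to the sets $gU$ and $gU^c$. A non-trivial finitely generated subgroup $C\leq V$ fixes a vertex of $S$ if and only if no $gU$ separates $\partial C$.
\end{lem}
\begin{proof}
Give the Cantor set $\partial V$ a visual metric. As $g$ leaves every finite subset of $V$, the smaller of the diameters of $gU$ and $gU^c$ tends to zero. So for any cuts $U_1\subseteq U_2$, only finitely many $g$ have $gU$ or $gU^c$ between $U_1$ and $U_2$. The tree $S$ therefore exists \cite[Section II.1]{DD89}. The stabiliser of $\{U,U^c\}$ is finite, hence trivial.

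Suppose no $gU$ separates $\partial C$. Orient each edge of $S$ towards the side containing $\partial C$. An infinite oriented ray would give a strictly decreasing sequence of cuts containing $\partial C$, with diameters tending to zero. This is impossible as $\partial C$ has at least two points. So there is a unique sink, which $C$ fixes.

Conversely, suppose that $C$ fixes a vertex and that some edge of $S$ separates $\partial C$. Let $U'$ be the side of this edge away from the fixed vertex. Then $cU'\cap U'=\emptyset$ for $1\neq c\in C$. But the non-empty open subset $U'\cap\partial C$ of $\partial C$ contains a fixed point of some such $c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cleave}]
First, every cut separates some edge. Otherwise Lemmas \ref{nest} and \ref{dual} give a non-trivial free splitting of $V$ in which all incident edge groups are elliptic. This yields a non-trivial free splitting of $L$, which is impossible.

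Choose the admissible action to minimise the sum of $\max(2\rk L_e-1,0)$ over the orbits of edges. Suppose that a cut $U$ at $v$ separates only the edge $e$, and put $C=L_e$. By Lemma \ref{nest} we may assume that $U$ is nested with its $C$-translates. If $g\in V\smallsetminus C$, then $gU$ separates only $ge\neq e$. Let $U'$ be whichever of $U,U^c$ misses $\partial L_{ge}$, and let $U''$ be whichever of $gU,gU^c$ misses $\partial L_e$. Then $U'\cap U''$ separates no edge, so it is empty. Thus $U$ is nested with all its $V$-translates.

Let $S$ be the tree of Lemma \ref{dual}. The edges of $S$ which separate $\partial C$ are exactly the $C$-translates of $\{U,U^c\}$. They form a subtree $S_e$, since a cut lying between two cuts that separate $\partial C$ also separates it. The subtrees $gS_e$, for $gC\in V/C$, partition the edges of $S$. Replace each of them by the cone on its vertex set. The result is a $V$-tree $S'$.

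Blow up the vertices of $T$ in the orbit of $v$ to copies of $S'$. Attach the edge $ge$, for $g\in V$, to the cone point of $gS_e$. Attach every other edge at $v$, equivariantly, to a vertex of $S$ fixed by its stabiliser; this exists by Lemma \ref{dual}. Since there are no inversions, each edge in the $L$-orbit of $e$ now has exactly one end at a cone point, and each cone point lies on exactly one such edge. Collapse these edges, and call the resulting tree $T'$.

Each vertex stabiliser of $T'$ is a free factor of a vertex stabiliser of $T$. The edge $e$ has been replaced by one edge for each vertex of $S_e$, whose stabiliser is the stabiliser of that vertex in $C$. These groups intersect trivially in pairs, so $T'$ is admissible. Now $C$ acts on $S_e$ with one orbit of edges, trivial edge stabilisers and no fixed vertex. So either $C=C_1*C_2$ with both factors non-trivial, or $C=C_1*\Z$, where the $C_i$ represent the new edge groups. In both cases the sum has strictly decreased, a contradiction.
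\end{proof}

From now on the action is as in Proposition \ref{cleave}.

\subsection{Filling}
For a non-trivial finitely generated free group $C$, let $E(C)$ be the module of locally constant functions $\partial C\to k$, modulo the constants. It is isomorphic to $H^1(C;kC)$, made into a left module by inversion. In particular it is non-zero and finitely presented. The Mayer--Vietoris sequence identifies
\begin{equation}\label{MV}
H^2(L;kL)=\operatorname{coker}\Big(\bigoplus_{v}E(L_v)\longrightarrow\bigoplus_{e}E(L_e)\Big).
\end{equation}
Here the sums run over all vertices and edges of $T$, and a function on $\partial L_v$ is sent to its restrictions to the $\partial L_e$ for $e$ at $v$.

We shall replace the $E(L_e)$ by finite quotients without causing any further collapse. This is a linear analogue of group-theoretic Dehn filling, as used by Wise \cite{Wis21} for malnormal splittings. Say that an element of $E(L_e)$ has \emph{radius $R$ about} a vertex $x\in X_e$ if its value at an end depends only on the first $R$ edges of the ray from $x$ to that end. For fixed $x$ and $R$, these elements form a finite-dimensional subspace.

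\begin{lem}\label{radius}
There is a constant $R$ with the following property. Let $e_0$ be an edge at a vertex $v$, and let $0\neq f\in E(L_v)$. Then for some edge $e\neq e_0$ at $v$, the restriction of $f$ to $\partial L_e$ is non-zero in $E(L_e)$ and has radius $R$ about some vertex of $X_e$.
\end{lem}
\begin{proof}
There are finitely many orbits of vertices, so we may fix $v$. For an edge $e$ at $v$ and an oriented edge $\epsilon$ of $X_e$, let $Z_\epsilon\subseteq\partial V$ be the set of ends beyond $\epsilon$. Let $\Phi(e,\epsilon)$ be the space of locally constant functions on $Z_\epsilon$ which are constant on $Z_\epsilon\cap\partial L_{e'}$ for every $e'\neq e$.

This space is finite-dimensional. Indeed, only finitely many edges $e'\neq e$ are separated by $Z_\epsilon$, because $X_{e'}$ must then contain $\epsilon$. Suppose that a function in $\Phi(e,\epsilon)$ vanishes on $Z_\epsilon\cap\partial L_{e'}$ for each of these. Its extension by zero is constant on $\partial L_{e'}$ for all $e'\neq e$. By Proposition \ref{cleave} the extension is constant, hence zero.

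There are finitely many $V$-orbits of pairs $(e,\epsilon)$. So there is $R'$ such that every function in every $\Phi(e,\epsilon)$ depends only on the first $R'$ edges beyond $\epsilon$. Put $R=\delta+1+R'$.

Now let $f$ be non-constant. Choose a vertex $o\in X_{e_0}$, and let $x_e$ be the vertex of $X_e$ nearest to $o$. The function $f$ is non-constant on $\partial L_e$ for only finitely many $e$, and by Proposition \ref{cleave} for at least one $e\neq e_0$. Among these edges $e\neq e_0$, choose one for which $d(o,x_e)$ is largest.

Let $\epsilon$ be any edge of $X_e$ at distance $\delta$ from $x_e$, oriented away from $x_e$. Suppose that $e'\neq e$ and that $\partial L_{e'}$ meets $Z_\epsilon$. The ray from $o$ to a point of $Z_\epsilon\cap\partial L_{e'}$ passes through $x_e$ and then $\epsilon$. It enters $X_{e'}$ at $x_{e'}$ and stays there. By \eqref{overlap}, $X_{e'}$ does not contain the segment from $x_e$ to $\epsilon$, so $d(o,x_{e'})>d(o,x_e)$. Hence $e'\neq e_0$, and $f$ is constant on $\partial L_{e'}$ by the choice of $e$.

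Thus $f|_{Z_\epsilon}\in\Phi(e,\epsilon)$ for every such $\epsilon$. So the restriction of $f$ to $\partial L_e$ has radius $R$ about $x_e$.
\end{proof}

Choose non-zero finite quotient modules $\bar E_e$ of the $E(L_e)$, equivariantly in $e$, so that no non-zero element of radius $R$ dies. This refers to all vertices of $X_e$, in the trees at both endpoints of $e$. These vertices fall into finitely many $L_e$-orbits, so Lemma \ref{rfmod} allows such a choice. Put
\[Q_v=\operatorname{coker}\Big(E(L_v)\longrightarrow\bigoplus_{e\text{ at }v}\bar E_e\Big).\]

\begin{lem}\label{fill}
The $kL_v$-module $Q_v$ is finitely presented, and $\bar E_{e_0}\to Q_v$ is injective for every edge $e_0$ at $v$.
\end{lem}
\begin{proof}
The direct sum is a finite sum of modules induced from finite modules over finitely generated subgroups. So it is finitely presented, and $E(L_v)$ is finitely generated. If $f\in E(L_v)$ maps into the summand $\bar E_{e_0}$, then it dies in $\bar E_e$ for every $e\neq e_0$. Lemma \ref{radius} gives $f=0$.
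\end{proof}

By Lemma \ref{rfmod} we may now choose finite quotients $\bar Q_v$ of the $Q_v$, equivariantly in $v$, into which all the incident $\bar E_e$ inject.

\subsection{Gluing}

\begin{lem}\label{glue}
For any such choices of $\bar E_e$ and $\bar Q_v$, there is a finite index normal subgroup $N$ of $L$ with $b_2(N;k)\geq\dim\bar Q_v$ for all $v$.
\end{lem}
\begin{proof}
By admissibility there is a finite quotient $O$ of $L$ such that each $L_v$ acts on $\bar Q_v$ through its image in $O$. Let $M$ be a free $kO$-module of large finite rank. Choose $L_v$-embeddings $\iota_v\colon\bar Q_v\to M$ with $\iota_{gv}(gq)=g\iota_v(q)$ for $g\in L$.

Orient the edges of $T$ invariantly. An edge $e$ from $v$ to $w$ gives two $L_e$-embeddings of $\bar E_e$ in $M$, through $\iota_v$ and $\iota_w$. The module $M$ is free over the group algebra of the image of $L_e$ in $O$. By Lemma \ref{twist} there is an $L_e$-automorphism $u_e$ of $M$ with $u_e\iota_v=\iota_w$ on $\bar E_e$. We may arrange that $u_{ge}=gu_eg^{-1}$.

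Take the direct sum of one copy of $M$ for each vertex of $T$, with the action $g(v,m)=(gv,gm)$. Let $M'$ be its quotient by the relations $(v,m)=(w,u_em)$, for all edges $e$ from $v$ to $w$. Since $T$ is a tree, each summand maps isomorphically onto $M'$. So $M'$ is a finite $L$-module, each $\bar Q_v$ embeds in it, and the two resulting embeddings of each $\bar E_e$ agree.

We obtain an $L$-map $\bigoplus_eE(L_e)\to M'$. It kills the image of each $E(L_v)$, by the definition of $Q_v$. By \eqref{MV} it defines a map $H^2(L;kL)\to M'$, whose image contains every $\bar Q_v$. Let $N$ be the kernel of the action on $M'$. The map factors through the coinvariants $H^2(L;kL)_N$. As $L$ has a finite aspherical 2-complex, these coinvariants are $H^2(L;k[L/N])=H^2(N;k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{virtualH2}]
The first assertion follows from Lemma \ref{glue}, since $\bar Q_v\supseteq\bar E_e\neq0$.

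Suppose that $b_2(N;k)\leq1$ always. Then $\dim\bar E_e=\dim\bar Q_v=1$ for all permitted choices. By Lemma \ref{rfmod} we can make any given finite-dimensional subspace of $E(L_e)$ inject into $\bar E_e$, so $E(L_e)=\bar E_e$ is one-dimensional. Similarly $Q_v$ is one-dimensional. Hence adjacent edges have the same image in \eqref{MV}, and $H^2(L;kL)$ has dimension at most one. It is non-zero by the first assertion.

Bowditch \cite{Bow04} proved that if a group $L$ is of type $\mathrm{FP}_2$ over a field $k$, and $H^2(L;kL)$ has a one-dimensional invariant subspace, then $L$ is virtually a closed surface group. This completes the proof.
\end{proof}

\section{Profinite completions of 2-orbifold groups}\label{sec:orbs}

Keep the notation $\Sigma,r,b,\Delta$ of Section \ref{sec:pro2}, and put $\Pi=\widehat{\pi_1\Sigma}$. We treat surfaces and circle bundles over them together.

\begin{theorem}\label{central}
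Let $G$ be a finitely generated residually finite group. Let $Z$ be a closed central subgroup of $\hat G$, either trivial or isomorphic to $\hat\Z$, such that $\hat G/Z\cong\Pi$. Then $G\cap Z$ is cyclic and dense in $Z$, and $G/(G\cap Z)\cong\pi_1\Sigma$.
\end{theorem}
\begin{proof}
Let $G'$ be the image of $G$ under $\hat G\to\Pi\to\Delta$. It is a finitely generated dense subgroup of $\Delta$.

\emph{Step 1: $Z$ dies in $\widehat{G'}$.} Let $N\leq G'$ have finite index, and let $\Gamma\leq\hat G$ be the preimage of its closure in $\widehat{G'}$. Then $\Gamma$ is an extension of the open subgroup $\Gamma Z/Z$ of $\Pi$ by a procyclic group. With Lemma \ref{lower} this gives
\[r[G':N]+1\leq b_1(N)\leq\dim H^1(\Gamma;k)\leq r[\hat G:\Gamma Z]+3.\]
If $Z$ survived in $\widehat{G'}$, there would be subgroups $N$ of arbitrarily large index with $Z\not\leq\Gamma$. For these, $[\hat G:\Gamma Z]\leq[G':N]/2$, a contradiction.

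So the map $\Pi\to\Delta$ factors through a surjection $\Pi\to\widehat{G'}$. It follows that $\Delta$ is the pro-2 completion of $G'$, and that
\begin{equation}\label{upper}
b_1(N;k)\leq r[G':N]+1+b\quad\text{for every finite index subgroup }N\leq G'.
\end{equation}

\emph{Step 2: $G'$ is virtually free or virtually a closed surface group.} Let $H\leq G'$ and $V,A,A',F$ be given by Theorem \ref{structure}. For $N\leq H$ of finite index, \eqref{upper} gives
\begin{equation}\label{btwo}
b_2(N;k)=\chi(N)-1+b_1(N;k)\leq b.
\end{equation}
Suppose that $H$ is not free. By the theorems of Grushko and Stallings, $H=L*L'$ with $L$ one-ended. We check that the action of $L$ on the Bass--Serre tree of the HNN extension $H*F$ is admissible.

Since $L$ is a free factor of $H*F$, its vertex and edge stabilisers are free factors of conjugates of $V$ and $A$, so they are finitely generated. Free factors are malnormal, and $A$ meets each $V$-conjugate of $A'$ trivially. So distinct adjacent edges have trivially intersecting stabilisers, and hence so do any two distinct edges. Finally, the isomorphism $A\to A'$ extends to an automorphism of $V$, which gives a homomorphism $H*F\to V\rtimes\Z$ restricting to the identity on $V$. Thus $H*F$ induces the full profinite topology on $V$, and therefore on the free factors of its conjugates.

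Each finite index subgroup of $L$ is a retract of a finite index subgroup of $H$, so it has $b_2(-;k)\leq b$ by \eqref{btwo}. Theorem \ref{virtualH2} now shows that $b=1$, that $L$ is virtually a closed surface group, and that $b_2(N;k)=1$ for some finite index normal subgroup $N$ of $L$. If $L'\neq1$, choose a non-trivial finite quotient $O$ of $L'$. The kernel of $H\to(L/N)\times O$ has a free factor isomorphic to $N*N$, contrary to \eqref{btwo}. So $H=L$.

\emph{Step 3: conclusion.} Being torsion-free, $G'$ is itself free or a closed surface group \cite{Sta68,EM80}. The group $H_1(G';\Z)\otimes\Z_2=\Delta^{\rm ab}$ is torsion-free, which excludes closed non-orientable surfaces. The values $b_1(G')=r+1+b$ and $b_1^{(2)}(G')=r$ then force $G'\cong\pi_1\Sigma$.

By the Hopf property, the surjection $\Pi\to\widehat{G'}$ is an isomorphism. So $Z$ is the kernel of $\hat G\to\widehat{G'}$. Hence the kernel $R$ of $G\to G'$ equals $G\cap Z$ and is dense in $Z$. Since $R$ is central and $G'$ is finitely presented, $R$ is finitely generated. Then $\hat R\cong\bar R=Z$, so $R$ is trivial or infinite cyclic.
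\end{proof}

Taking $Z=1$ shows that non-abelian free groups and closed orientable hyperbolic surface groups are absolutely profinitely rigid. The abelian cases are elementary. The next result completes the proof of the second theorem of the introduction.

\begin{clly}\label{fuchsian}
Every Fuchsian group $B$ is absolutely profinitely rigid.
\end{clly}
\begin{proof}
Let $B'$ be finitely generated and residually finite with $\widehat{B'}\cong\hat B$. By \cite[Theorem 1.1]{BCR16}, a lattice in a connected Lie group with the same completion as $B$ is isomorphic to $B$. So it suffices to realise $B'$ as a lattice in $\mathrm{PSL}_2(\R)$. Choose a torsion-free finite index normal subgroup $\pi_1\Sigma$ of $B$. By Theorem \ref{central}, the corresponding subgroup of $B'$ is also isomorphic to $\pi_1\Sigma$.

Suppose that $B$ is cocompact. The group $\hat B$ has no non-trivial finite normal subgroup \cite[Corollary 5.2]{BCR16}, so neither does $B'$. By Nielsen realisation \cite{Ker83}, $B'$ is a cocompact lattice in $\mathrm{Isom}(\mathbb H^2)$. It preserves orientation because $\hat B$ acts trivially on $H^2(\Pi;\Z/3)=H^2(\Sigma;\Z/3)$.

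Otherwise $B$ is a free product of cyclic groups. Every finite subgroup of $\hat B$ is conjugate into one of the finite factors \cite[Theorem 5.1]{BCR16}, and these are malnormal in $\hat B$ \cite[Theorem 9.1.12]{RZ10}. So the non-trivial finite subgroups of $B'$ are cyclic and have finite normalisers. Write the virtually free group $B'$ as a reduced finite graph of finite groups. The vertex groups are cyclic, so every edge group has infinite normaliser: it is normalised by the stable letter if the edge is a loop, and by both adjacent vertex groups if not. The edge groups are therefore trivial. Thus $B'$ is a free product of cyclic groups which is not virtually cyclic, and such a group is a lattice in $\mathrm{PSL}_2(\R)$.
\end{proof}

\section{Theorems}\label{sec:thms}

We now prove the first theorem of the introduction, in the following two parts. See \cite{Sco83} for the facts used about Seifert fibre spaces.

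\begin{theorem}\label{closed}
Let $M$ be a closed Seifert fibre space and $G$ a finitely generated residually finite group. Then $\hat G\cong\widehat{\pi_1M}$ if and only if one of the following holds:
\begin{itemize}
\item $G\cong\pi_1M$;
\item $M$ has geometry $\HR$, and $G\cong\pi_1M_\kappa$ for some $\kappa$ coprime to the orders of the cone points.
\end{itemize}
\end{theorem}

\begin{theorem}\label{bounded}
If $M$ is a Seifert fibre space with non-empty boundary, then $\pi_1M$ is absolutely profinitely rigid.
\end{theorem}

\subsection{Recovering the fibre}

\begin{prop}\label{fibre}
Let $M$ be a Seifert fibre space over a hyperbolic orbifold with group $B$. Let $G$ be finitely generated and residually finite with $\hat G=\widehat{\pi_1M}$, and let $Z$ be the closure of the fibre subgroup. Then $G$ is torsion-free, $R=G\cap Z$ is infinite cyclic and dense in $Z$, and $G/R$ is residually finite with completion $\hat B$. If $M$ is closed, then $G/R$ is virtually a closed surface group.
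\end{prop}
\begin{proof}
The group $\widehat{\pi_1M}$ is torsion-free, $Z\cong\hat\Z$, and $\hat G/Z=\hat B$. Choose an orientable surface $\Sigma$ finitely covering the base, such that $\pi_1\Sigma$ acts trivially on the fibre subgroup. The preimage of $\Pi$ in $\hat G$ contains $Z$ as a central subgroup, and it is the completion of a finite index subgroup of $G$. Theorem \ref{central}, applied to this subgroup, shows that $R$ is infinite cyclic and dense in $Z$, and that $G/R$ is virtually $\pi_1\Sigma$. Finally $G/R$ embeds in $\hat G/Z=\widehat{G/R}$.
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem \ref{closed}]
Suppose that $\hat G\cong\widehat{\pi_1M}$. If $\pi_1M$ is finite or infinite cyclic, then $G\cong\pi_1M$. If $\pi_1M$ is infinite dihedral, then $G$ has an infinite cyclic subgroup of index two on which the other coset acts by inversion, so again $G\cong\pi_1M$. This deals with the geometries $\mathbb S^3$ and $\mathbb S^2\times\R$.

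In the other cases we claim that $G=\pi_1M'$ for a closed aspherical Seifert fibre space $M'$, which for the moment may be non-orientable. If the base is Euclidean, then $G$ is torsion-free and virtually nilpotent of Hirsch length three, since these properties pass from $\hat G$ to $G$. So $G$ is the group of a closed flat or Nil manifold \cite{Dek96}, and these are Seifert fibred. If the base is hyperbolic, Proposition \ref{fibre} shows that $G$ is a torsion-free finite extension of the group of a circle bundle over a closed aspherical surface. So $G$ is a Poincar\'e duality group of dimension three with an infinite cyclic normal subgroup, and such a group is the group of a closed Seifert fibre space \cite{Bow04}. In both cases goodness gives $H^3(M';\Z/3)\cong H^3(M;\Z/3)\neq0$, so $M'$ is orientable.

We can now apply the classification of Wilkes \cite{Wil17}. It shows that $M'$ is homeomorphic to $M$ if the base is Euclidean. If the base is hyperbolic, it shows that $M$ and $M'$ have the same base orbifold and that the isomorphism preserves the closure of the fibre. If this base is orientable, it shows further that $M'$ is homeomorphic to $M$ or, when the Euler number vanishes, to some $M_\kappa$.

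If the base is hyperbolic and non-orientable, pass to the double covers corresponding to the centralisers of the fibres. These have isomorphic completions and orientable base. Passing to this cover doubles the Euler number and lists each invariant $q_i/p_i\in\Q/\Z$ twice. An oriented Seifert fibre space is determined by its base, its Euler number and these invariants, and the fibration is unique in our geometries. So the conclusion for the covers gives the same conclusion for $M$ and $M'$.

Conversely, let $M$ have geometry $\HR$. Take the standard presentations of $\pi_1M$ and $\pi_1M_\kappa$ for the unnormalised invariants, with fibre $h$. They differ only in having the relations $a_i^{p_i}h^{q_i}$ and $a_i^{p_i}h^{\kappa q_i}$ respectively. Given $n$, change $\kappa$ modulo $\prod p_i$ so that it is coprime to $n$. Sending $h$ to $h^\kappa$ and fixing the other generators then gives an isomorphism $\pi_1M/\langle h^n\rangle\cong\pi_1M_\kappa/\langle h^n\rangle$. Every finite quotient of either group kills a power of $h$, so the two groups have the same finite quotients.
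\end{proof}

\begin{rmk}
Over an orientable base, the $M_\kappa$ are Hempel's surface bundles, whose monodromies are coprime powers of one periodic map; this is how the exceptions are stated in \cite{Wil17}. Over a non-orientable base they need not be bundles over the circle; compare \cite[Section 10]{Wil18}. For example, the manifolds over $\R P^2(5,5)$ with invariants $(5,1),(5,-1)$ and $(5,2),(5,-2)$ are distinct, have the same finite quotients, and have finite first homology.
\end{rmk}

\subsection{Manifolds with boundary}

\begin{proof}[Proof of Theorem \ref{bounded}]
Let $G$ be finitely generated and residually finite with $\hat G=\widehat{\pi_1M}$. If the base is not hyperbolic, then $\pi_1M$ is $\Z$, $\Z^2$ or the Klein bottle group. The first two are rigid. In the third case $G$ is torsion-free and non-abelian with a subgroup $\Z^2$ of index two, so it is the Klein bottle group.

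Otherwise the base group has the form $B=\Z/p_1*\cdots*\Z/p_m*F$, with $F$ free, and it is isomorphic to a Fuchsian group. By Proposition \ref{fibre} and Corollary \ref{fuchsian}, $G$ is a torsion-free extension of $B$ by an infinite cyclic group $R=\langle h\rangle$. It is the amalgam over $R$ of the preimages of the displayed factors.

The preimage of $\Z/p_i$ is torsion-free and virtually cyclic, so it is infinite cyclic, with a generator whose $p_i$-th power is $h$. The preimage of $F$ is $R\rtimes F$. Since $\mathrm{Aut}(F)$ is transitive on the non-trivial homomorphisms $F\to\Z/2$, this group is determined, up to an isomorphism fixing $h$, by whether $R$ is central. Thus $G$ is determined by $B$ and by whether $Z=\bar R$ is central in $\hat G$. The same description applies to $\pi_1M$, so $G\cong\pi_1M$.
\end{proof}

\end{document}
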